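\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\poly}{{\rm poly}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bOne}{\mathbf{1}}
\newcommand{\cnt}{\mathrm{cnt}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Pat}{P\v{a}tra\c{s}cu}

\begin{document}

\title{Storing a Random Walk with Constant Redundancy\\ and Constant Query Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how to compress a length-$n$ walk on a fixed directed graph $G$ so that each of its vertices can be read back quickly. Viola, Weinstein and Yu (SODA'20) obtained constant query time with $\lg\kappa(G,n)+O(\lg n)$ bits, where $\kappa(G,n)$ is the number of such walks. To reach the \emph{point-wise} optimum of $\sum_i\lg\deg(v_i)+O(1)$ bits they needed $O(\lg n)$ time, and they asked whether constant time is possible.

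We show that it is. For every directed graph, one deterministic word-RAM data structure meets either benchmark up to $O(1)$ bits, with $O(1)$ worst-case query time. The same holds for the zeroth-order entropy of a string whose symbols have constant frequencies, where the best known redundancy was polylogarithmic.

The query algorithm of this data structure knows the size of its memory. For ergodic Markov chains we also remove that knowledge: in the cell-probe model there is a \emph{prefix-free} code with $O(1)$ probes per query whose expected length is the entropy plus $O(1)$. The proof samples a uniform string of Hamming weight $n/2$, up to statistical distance $o(1)$, with $O(1)$ adaptive cell probes per bit. This had been conjectured to be impossible.
\end{abstract}

\section{Introduction}

Suppose that a server holds a sequence of correlated files $(X_1,\ldots,X_n)\sim\mu$. It would like to spend about $\lg(1/\mu(x))$ bits on the outcome $x$, as an arithmetic coder does, and still return any single file after a few memory accesses. This is the problem of \emph{locally decodable source coding}. The two goals conflict because an optimal code gives data-dependent lengths to the parts of $x$. Locating the $i$th part then appears to require a prefix sum of lengths, and prefix sums cannot be supported in constant time with small redundancy \cite{PV10}.

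Viola, Weinstein and Yu \cite{VWY20} observed that, for unrestricted $\mu$, this problem contains every static data structure problem. They proposed finite Markov chains as the basic correlated source for which a good solution might exist. This leads to the following question.
\begin{quote}
Can every walk on a fixed graph be stored within $O(1)$ bits of its information content, so that each vertex is retrieved in $O(1)$ time?
\end{quote}

\subsection{Main Results}

There are two natural space benchmarks for a walk $x=(v_0,\ldots,v_n)$ on $G$. The \emph{worst-case} benchmark is $\lg\kappa(G,n)$, the logarithm of the number of length-$n$ walks. The \emph{point-wise} benchmark is $\lg|G|+\sum_{i<n}\lg\deg(v_i)$, where $\deg$ is the out-degree.

The main theorem of \cite{VWY20} meets the first benchmark in constant time, with redundancy $O(1)$ if $G$ is strongly connected and $O(\lg n)$ otherwise. For the second benchmark that paper achieves redundancy $O(1)$ with query time $O(\lg n)$. We obtain constant redundancy and constant time in all cases.

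\begin{theorem}[Informal]\label{thm_informal}
Let $G$ be any fixed directed graph. A length-$n$ walk on $G$ can be stored in
\[
\sum_{i=0}^{n-1}\lg\deg(v_i)+O(1)\ \text{ bits,}\qquad\text{or alternatively in}\qquad \lg\kappa(G,n)+O(1)\ \text{ bits,}
\]
so that a deterministic word-RAM algorithm, given the size of the data structure, retrieves any $v_i$ in $O(1)$ worst-case time. The algorithm uses a lookup table of $2^{(\lg n)^{\varepsilon}}$ bits that is independent of the walk, for any fixed $\varepsilon>0$.
\end{theorem}

The formal version, Theorem~\ref{thm_main}, allows arbitrary edge weights. For the worst-case benchmark it also keeps the trade-off of \cite{VWY20}, namely time $O(1+\lg\lg n/\lg\lg\ell)$ with an $\ell$-bit table, once $\ell$ exceeds a fixed power of $\lg n$.

A reduction in \cite{VWY20} shows that progress on the point-wise benchmark implies progress on the \emph{Dictionary} problem. There, a string with symbol frequencies $(f_a)$ must be stored in close to $H_0=\sum_a f_a\lg(n/f_a)$ bits. We get the following.

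\begin{corollary}\label{cor_dict}
Fix $\gamma>0$. A string of length $n$ with known frequencies $f_a\ge\gamma n$ can be stored deterministically in $H_0+O(1)$ bits, with $O(1)$ worst-case access time and a table as above. In particular, for $\gamma n\le K\le(1-\gamma)n$, membership in a $K$-subset of an $n$-element universe is supported with $\lg\binom nK+\frac12\lg n+O(1)$ bits.
\end{corollary}

When the size of a data structure depends on the input, the size itself carries information. Theorem~\ref{thm_informal} takes it as given, just as the point-wise construction of \cite{VWY20} takes the root label of its tree as given. Writing the size down costs $\lg n+O(1)$ bits. Our second result avoids this cost on average. It is stated in the cell-probe model with $\Theta(\lg n)$-bit words.

\begin{theorem}[Prefix-free compression]\label{thm_prefix}
Let $\mu$ be the law of the first $n$ steps of a fixed irreducible aperiodic Markov chain. There is a prefix-free code of expected length $H(\mu)+O(1)$ such that every vertex of every walk is decoded with $O(1)$ probes. The decoder is not told the length of the codeword.
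\end{theorem}

Every prefix-free code has expected length at least $H(\mu)$, so both bounds are optimal up to the constants. The proof also gives the following.

\begin{theorem}[Hamming slices]\label{thm_slice}
Fix $\gamma>0$ and let $\gamma n\le K\le(1-\gamma)n$.
\begin{enumerate}
\item The uniform distribution on $n$-bit strings of weight $K$ can be sampled within statistical distance $o(1)$, each output bit making $O(1)$ adaptive probes to uniformly random words.
\item With shared randomness, any such string can be stored in $\lg\binom nK+r+O(1)$ bits with $O(1)$ worst-case probes per query, for any integer $r\geq 1$. The construction fails with probability at most $2^{1-r}+O(n^{-1/2})$, and otherwise all queries are answered correctly.
\end{enumerate}
\end{theorem}

Alekseev, G\"o\"os, Myasnikov, Riazanov and Sokolov \cite[Section 7]{AGMRS} conjectured that sampling the slice $K=n/2$ takes $\omega(1)$ adaptive cell probes. The first item disproves this for sampling with any constant error.

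\begin{remark}
One natural statement remains open: a deterministic prefix-free code with $O(1)$ probes and $O(1)$ redundancy on \emph{every} walk. Theorem~\ref{thm_informal} gives it up to knowledge of the size, and Theorem~\ref{thm_prefix} gives it in expectation. The code of Theorem~\ref{thm_prefix} is not explicit. We also do not address the online setting of \cite{VWY20}.
\end{remark}

\subsection{Technical Overview}

We begin with a wasteful representation. Cut the walk into blocks of polylogarithmic length, and give every block a slot of fixed size. The memory states that decode to $x$ then form a \emph{box}, that is, a product of intervals, of density about $\mu(x)$. All the waste lies in the freedom to choose a point of this box. We spend that freedom on storing other bits of the same walk, which can then be deleted from memory.

If every word were either completely free or completely fixed, we could read the extra bits from a Reed--Solomon syndrome of the memory. A syndrome depends on all the words, but it has a near-linear circuit. We give each gate a memory cell, which holds the value of the gate plus a word of data. That word is recovered by one subtraction, so the circuit costs no space.

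The main difficulty is that intervals have arbitrary lengths, and we cannot afford to lose a fraction of a bit on each. We merge the fractional parts along a binary tree. The merge at a node depends on the total length of its subtree, which a query can neither compute nor look up. We therefore make the merge a \emph{linear} form in which only the coefficients depend on that total. A branching program that permutes the wires of the circuit multiplies by these coefficients. No query ever learns them.

For Theorem~\ref{thm_prefix} we write the edge counts of the walk in a header. They determine the length of the codeword, and we must win back the bits that they occupy. We do so by sampling the walk \emph{conditioned} on its counts, and then converting the sampler into a data structure. To keep a count exactly fixed, we let its fluctuations in the blocks be the divergence of a flow on a hypercube. The flow on an edge is a sum of many small terms, each of which inspects one random block. Every block is shuffled at the end, so an output bit needs only one term.

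\subsection{Related work}

\Pat{} \cite{Pat08} introduced spillover representations and stored strings in $H_0+n/\poly\lg n$ bits with constant access time. Dodis, \Pat{} and Thorup \cite{DPT10} obtained constant redundancy for uniform strings. After \cite{VWY20}, Yu \cite{Yu20} gave dictionaries and arithmetic codes with polylogarithmic redundancy and constant \emph{expected} query time. Apart from its random bits, his dictionary wastes only $O(1)$ bits.

The closest result to ours is by Hu, Liang, Yu, Zhang and Zhou \cite{HLYZZ}. Their dictionary has constant worst-case query time and polylogarithmic redundancy, given a table and a hash function of $n^{\varepsilon}$ bits. It covers sparse sets as well, which we do not treat. Their ``augmented retrieval'' was developed further in \cite{HKLYZZ}, and dynamic entropy-coded arrays are studied in \cite{BHKLZ}.

Several of our ingredients come from earlier work. Hiding data in gates is a circuit version of the row sparsification in \cite{HLYZZ}, and it resembles randomized encodings \cite{AIK06}. Writing around fixed cells by means of a syndrome goes back to \cite{KT74}. Milestones are from \cite{VWY20}, and rare inputs pay for their own pointers as in \cite{Yu20}. Viola \cite{Vio12} showed that succinct data structures yield local samplers, and Lemma~\ref{lem_cover} is a partial converse. Lower bounds for sampling slices with \emph{bit} probes appear in \cite{Vio12,KOW24}.

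\section{Preliminaries}

Logarithms are binary, $[K]=\{0,\ldots,K-1\}$, and $n$ is sufficiently large. Hidden constants may depend on the graph and its weights.

\subsection{Graphs and Random walks}

Let $A$ be a nonnegative matrix whose positive entries are the edges of $G$. For a walk $y$, let $A(y)$ be the product of the weights of its edges.

Consider a strongly connected component $C$ that contains an edge, and let $\lambda_C$ and $h$ be its Perron eigenvalue and right eigenvector. Then $P(u,v)=A(u,v)h(v)/(\lambda_Ch(u))$ is an irreducible stochastic matrix on $C$. Every $k$-step walk $y$ in $C$ satisfies
\begin{equation}\label{eq_perron}
A(y)=\Theta\bigl(\lambda_C^k\,P(y)\bigr).
\end{equation}
We call $C$ \emph{branching} if some row of $P$ has two positive entries. In any other component, a walk is determined by its first vertex and its length, and we have $P(y)=1$.

\begin{lemma}\label{lem_markov}
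For a branching component there is $c>0$ such that the following hold for all large multiples $B$ of its period.
\begin{enumerate}
\item[(a)] Every $B$-step walk $y$ has $P(y)\le2^{-cB}$.
\item[(b)] Each cyclic class carries a distribution $\pi\ge c$ with $P^B(u,v)=(1\pm2^{-cB})\pi(v)$ for all $u,v$ in the class.
\item[(c)] For every real function $f$ on the edges there is $\theta$ such that, from any start, the sum of $f$ over $k$ steps differs from $\theta k$ by more than $t$ with probability $O(2^{-\Omega(t^2/k)})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Among any $|G|$ consecutive steps, one has probability less than $1$, which gives (a). Item (b) is the Perron--Frobenius theorem. For (c), let $\theta$ be the stationary mean of $f$, and solve $g-Pg=\bar f-\theta$, where $\bar f(u)=\sum_vP(u,v)f(u,v)$. The terms $f(v_{i-1},v_i)-\theta+g(v_i)-g(v_{i-1})$ are bounded martingale differences, so Azuma's inequality applies.
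\end{proof}

\subsection{Space Benchmarks}

For a length-$n$ walk $x$, put
\begin{equation}\label{eq_mu}
\mu(x)=A(x)/(\bOne^\top A^n\bOne).
\end{equation}
If $A$ is the adjacency matrix, then $\lg(1/\mu(x))=\lg\kappa(G,n)$. If each edge $(u,v)$ has weight $1/\deg(u)$, then $\bOne^\top A^n\bOne\le|G|$, so $\lg(1/\mu(x))$ is at most the point-wise benchmark. It therefore suffices to match $\lg(1/\mu(x))$.

\subsection{Word-RAM model and Succinct Data Structures}

We use the word-RAM with multiplication and division. A constant factor in the word size does not matter, so we fix $w=\lceil10\lg n\rceil$. The Elias code of an integer $k\ge1$ has $2\lfloor\lg k\rfloor+1$ bits and is parsed in constant time \cite{FW93}. For counters that may be zero we encode $k+1$.

We use the following observation of \cite{Pat08}. Suppose that a range of $O(w)$-bit integers is divided into $k$ consecutive intervals, \emph{sorted by length}. Then a table of $O(k)$ words finds the interval containing a given integer in constant time.

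We also need augmented $B$-trees with polynomially small loss, as in \cite{Pat08,Yu20}. A \emph{labeling} assigns a label to every string of length at most $B\le n$ over some alphabet. The label must determine the length of the string, and also the letter if the length is $1$. The label of a concatenation must be determined by the labels of the parts. Let $N(\varphi)$ be the number of strings with label $\varphi$.

\begin{lemma}\label{lem_block}
Suppose there are at most $T$ labels of each length, $2\le b\le\lg n$, and $T^b\le n$. The strings with label $\varphi$ can be encoded injectively by a \emph{spill} in $[K(\varphi)]$ and a \emph{body} of $M(\varphi)$ bits, where
\[
M(\varphi)=w\cdot\max\{0,\lfloor\lg N(\varphi)/w\rfloor-1\},\qquad K(\varphi)2^{M(\varphi)}\le(1+n^{-6})N(\varphi).
\]
In particular, $K(\varphi)\le2^{2w+1}$. Given $\varphi$, the spill and access to the body, one can descend the balanced $b$-ary tree over the string in constant time per level. Each step identifies the tuple of labels of the children. The lookup table has $O(BbT^b)$ words.
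\end{lemma}
\begin{proof}
A single letter needs no encoding. Cut a string of length $l\geq2$ into $\min(b,l)$ nearly equal parts and encode them recursively. Fix the tuple $(\varphi_1,\varphi_2,\ldots)$ of their labels.

We concatenate their spills by the method of \cite{DPT10}. Group them greedily into digits $y_i\in[K_i]$ with $2^{2w+1}\le K_i<2^{4w+2}$, and one smaller leftover digit. Start with the carry $c_0=0$, of range $R_0=1$. Let
\[
M_i=w+\lceil\lg R_{i-1}\rceil,\qquad D_i=\lfloor2^{M_i}/R_{i-1}\rfloor\in[2^w,2^{w+1}).
\]
Write $c_{i-1}D_i+(y_i\bmod D_i)$ in a field of $M_i$ bits, and carry $c_i=\lfloor y_i/D_i\rfloor$, of range $R_i=\lceil K_i/D_i\rceil$. Then $2^{M_i}R_i\le(1+2^{-w})^2R_{i-1}K_i$. The last carry and the leftover digit form a new spill. Each digit can be read from at most two fields and this spill.

The new body starts with the bodies of the parts. They fit, because $N(\varphi)\ge\prod_iN(\varphi_i)$ implies $M(\varphi)\ge\sum_iM(\varphi_i)$. The fields come next. We make the total length exactly $M(\varphi)$ by moving trailing bits into the spill, or low-order bits of the spill into the body. The second operation rounds the range of the spill up by less than $1$. It occurs only if $M(\varphi)>0$, and then $N(\varphi)/2^{M(\varphi)}\ge2^w$.

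Finally, place the spill ranges of the at most $n$ tuples side by side, sorted by length, so that the spill identifies the tuple in constant time. Since $N(\varphi)$ is the sum of $\prod_iN(\varphi_i)$ over the tuples, this node loses a factor of at most $1+n^{-8}$. There are fewer than $n$ internal nodes, which proves the size bound. That bound also shows that only $O(w)$ bits were moved into the spill, so each step is undone in constant time.
\end{proof}

\section{Succinct Data Structures for Storing Random Walks}

\begin{theorem}\label{thm_main}
Fix $A$ and define $\mu$ by \eqref{eq_mu}. There is a constant $C_A$ such that, for all $2\le b\le\sqrt{\lg n}$ and $s\le n^2$, a deterministic data structure of $s$ bits can store every length-$n$ walk $x$ with
\[
\lg(1/\mu(x))+C_A\le s.
\]
Given $s$, any vertex is retrieved in $O(\lg\lg n/\lg b)$ worst-case time on a word-RAM. The lookup table depends only on $A,n,b$ and has $(\lg n)^{O(b)}$ bits. If $A$ is a $0/1$ matrix, it has $2^{O(b)}\poly\lg n$ bits.
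\end{theorem}

Theorem~\ref{thm_informal} is the case $b=\lfloor(\lg n)^{\varepsilon/2}\rfloor$. In the next two subsections we store a bit string $\Pi$, the \emph{payload}, together with a point $z$ that we may choose from a given box $Z$.

\subsection{Warmup: Whole Words}\label{sec_warmup}

We store $z$ explicitly and attach a \emph{linear circuit} to it. Its values are $O(w)$-bit strings, added either bitwise or modulo a power of two. Every gate has a memory cell and a \emph{rule}, which can be evaluated in constant time from the index of the gate.
\begin{itemize}
\item The rule of an input gate is any function of $z$, or of the cells of an earlier circuit.
\item The rule of any other gate is a linear function of $O(1)$ earlier cells. The choice of these cells may depend on $Z$, but not on the point $z\in Z$.
\end{itemize}
Each gate is assigned a piece of the payload as long as its cell, and
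\[
\text{content of the cell}=\text{value of the rule}+\text{piece of the payload}.
\]
This has two consequences. First, the piece is recovered in constant time and need not be stored elsewhere, so the circuit takes no extra space. Second, for fixed $Z$ and $\Pi$, each cell holds the value that its gate would have without the payload, plus a constant independent of the inputs.

\begin{lemma}\label{lem_mds}
For $h\le w$ there is an $\F_2$-linear circuit with $2^h$ input words, $2^h$ output words and $O(2^hw^3)$ gates with the following property. For any $k$ inputs and any values of the others, the first $k$ outputs are a bijective function of those $k$ inputs. The rules use a table of $O(w^3)$ words.
\end{lemma}
\begin{proof}
We use the polynomial basis of \cite{LCH14}. Let $\beta_0,\ldots,\beta_{w-1}$ be a basis of $\F_{2^w}$ over $\F_2$. For $v\in[2^h]$ with bits $v_t$, put $\alpha_v=\sum_tv_t\beta_t$. The polynomial
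\[
s_i(X)=\prod_{a\in\mathrm{span}(\beta_0,\ldots,\beta_{i-1})}(X-a)
\]
is $\F_2$-linear and has degree $2^i$. On inputs $(u_v)$, let output $j$ be $\sum_vu_v\prod_is_i(\alpha_v)^{j_i}$. The product is a polynomial of degree $j$ evaluated at $\alpha_v$. So the relevant $k\times k$ matrix is an invertible triangular matrix times a Vandermonde matrix.

The value $s_i(\alpha_v)=\sum_{t\ge i}v_ts_i(\beta_t)$ does not depend on $v_0,\ldots,v_{i-1}$. Hence the outputs can be computed in $h$ stages on an array $y$, where stage $i$ replaces the index bit $v_i$ by $j_i$:
\[
y'(j_0,\ldots,j_i,v_{i+1},\ldots)=\sum_{v_i\in\{0,1\}}s_i(\alpha_v)^{j_i}\,y(j_0,\ldots,j_{i-1},v_i,v_{i+1},\ldots).
\]
For a field element $\sum_ra_r\beta_r$, its product with $s_i(\alpha_v)$ is $\sum_{t\ge i}\sum_rv_ta_r\cdot s_i(\beta_t)\beta_r$. We tabulate the words $s_i(\beta_t)\beta_r$ and accumulate each new entry by a chain of $2hw$ gates.
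\end{proof}

Suppose that $k$ words of $z$ are free and the others are fixed. By Lemma~\ref{lem_mds}, the encoder can make the first $k$ output cells equal $k$ further words of the payload. This saves $kw=\lg|Z|$ bits, and the decoder never needs to know which words were free.

\subsection{Fractional Lengths}

We first show how to multiply by a number that no query can compute.

\begin{lemma}\label{lem_mult}
Let $\tau_1,\ldots,\tau_k\in[n^3]$, with $k\le2n$, depend only on $Z$, and suppose each is computable in constant time. Let $f$ be an $O(w)$-bit integer computed by a fixed Boolean circuit of depth $O(\lg w)$ from the sums of the $\tau_u$ over $O(1)$ given ranges. Then multiplication by $f$ modulo $2^{O(w)}$ is computed by a linear circuit with $k\cdot w^{O(1)}$ gates and a table of $w^{O(1)}$ bits.
\end{lemma}
\begin{proof}
Each sum is determined by its residues modulo the primes $p\le w$, and Chinese remaindering has depth $O(\lg w)$ \cite{BCH86}. By Barrington's theorem \cite{Bar89}, each bit of $f$ is computed by a sequence of $w^{O(1)}$ instructions. An instruction selects a permutation of $[5]$ according to one residue of one sum. The selected permutations compose to a fixed $5$-cycle if the bit is $1$, and to the identity otherwise.

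For each bit take $5w$ wires, indexed by $(a,c)\in[5]\times[w]$. Put the input on wire $(0,0)$ and zero on the others. To execute an instruction with modulus $p$, use one layer of gates for each index $u$ in its range. This layer moves wire $(a,c)$ to $(a,c+\tau_u\bmod p)$ for $c<p$. Next, permute the first index as the instruction prescribes for the residue $c$. Then undo the shifts by another pass over the range.

Every gate copies one cell, whose address is found in constant time. At the end, a fixed wire holds the input times the bit. A final chain of gates adds these wires, multiplied by the corresponding powers of two.
\end{proof}

The next lemma is the main step. It extends the warmup to arbitrary intervals and loses only two bits in total.

\begin{lemma}[Box lemma]\label{lem_box}
There is an absolute constant $c_0$ for which the following holds. Let $1\le m\le n$ and $0\le m'\le n$, and let
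\[
Z=I_1\times\cdots\times I_m\times J_1\times\cdots\times J_{m'}\subseteq[2^{15w}]^m\times[2^w]^{m'}
\]
have density $\delta$. Here each $I_v$ is an interval of length at least $2^{4w}$, and each $J_v$ is a single point or all of $[2^w]$. Suppose that the endpoints of $I_v$ and $\lfloor n^2\lg|I_v|\rfloor$ can be computed in constant time from $v$ and access to any $z\in Z$.

Then any payload $\Pi$ with $(m+m')w^{c_0}\le|\Pi|\le n^2$ can be stored together with some $z\in Z$ in
\[
L\le|\Pi|+\lg(1/\delta)+2
\]
bits. Given $m,m',|\Pi|$ and $L$, any coordinate of $z$ and any $w$ consecutive bits of $\Pi$ are retrieved in constant time, using a table of $w^{O(1)}$ bits.
\end{lemma}
\begin{proof}
Add copies of the full interval until $m+1$ is a power of two. This does not change $\delta$. Arrange $1,\ldots,m$ as a complete binary search tree, so that each subtree is a range of indices. Put
\[
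K_v=|I_v|,\qquad r_v=z_v-\min I_v,\qquad x_v=r_v/K_v\in[0,1),\qquad\epsilon=n^{-3}.
\]

\paragraph{Capacities.}
Let $t_v=(\lfloor n^2\lg K_v\rfloor-1)/n^2$, so that
\begin{equation}\label{eq_slack}
2^{1/n^2}\le K_v/2^{t_v}\le2^{2/n^2}.
\end{equation}
Let $\sigma_v$ be the sum of the $t_u$ over the subtree of $v$. Writing $v',v''$ for the children of $v$, define
\[
\rho_v=w+(\sigma_v\bmod w),\qquad e_v=(t_v+\rho_{v'}+\rho_{v''}-\rho_v)/w.
\]
Node $v$ will produce $e_v$ free words and pass $\rho_v$ bits of freedom to its parent. For the missing children of a leaf we set $\rho=x=0$. Then $e_v$ is an integer between $1$ and $18$, and
\begin{equation}\label{eq_telescope}
w\sum_ve_v+\rho_{\rm root}=\sum_vt_v.
\end{equation}

Choose integers $R_v$ and $H_v$, as functions of $\sigma_v$, with
\[
R_v\in2^{\rho_v}\cdot[1+\epsilon,1+2\epsilon],\qquad\eta_v:=H_v/2^{3w}\in2^{-\rho_v}\cdot[1,1+\epsilon].
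\]
For missing children put $\eta=1$. These integers can be computed from $n^2\sigma_v$ in depth $O(\lg w)$. Indeed, expand $\rho_v$ in binary to $w$ places, multiply the corresponding hardwired approximations of the numbers $2^{\pm2^i}$, scale and round. Division and iterated multiplication have this depth \cite{BCH86}. Likewise, $e_v$ is computed in depth $O(\lg w)$ from three subtree sums.

\paragraph{The linear forms.}
Define
\[
o_v=\frac{R_v}{K_v}\bigl(r_v+x_{v'}+\eta_{v'}x_{v''}\bigr)\bmod1.
\]
Create input gates $a=\lfloor2^{23w}(r_v+x_{v'})/K_v\rfloor$ and $a'=\lfloor2^{20w}x_{v''}/K_v\rfloor$. By Lemma~\ref{lem_mult} with $\tau_u=n^2t_u$, compute $R_v(a+H_{v'}a')$ modulo $2^{23w}$, omitting the second term at a leaf. Divided by $2^{23w}$, this number is within $2^{3-19w}\le\epsilon2^{-e_vw}$ of $o_v$ modulo $1$.

For each $e=1,\ldots,18$, multiply the result by the indicator of $e_v=e$, again by Lemma~\ref{lem_mult}. We say that $v$ \emph{emits} the top $e$ words of the resulting cell. The words emitted for $e\ne e_v$ do not depend on $z$. Call the other $e_v$ words \emph{live}. The payload only adds a constant to their cell. So, for any prescribed values of the live words of $v$, there is an arc of length $(1-3\epsilon)2^{-e_vw}$ such that these values are attained whenever $o_v$ lies in the arc.

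\paragraph{All live words can be prescribed.}
Prescribe them arbitrarily. Consider the choices of coordinates in the subtree of $v$ that satisfy all prescriptions in that subtree. Let $S_v$ be the set of values that $x_v$ takes on these choices. We claim that $S_v$ is nonempty and that
\begin{equation}\label{eq_gaps}
\text{consecutive points of $S_v+\Z$ are at distance at most $2^{-\rho_v}$.}
\end{equation}
For a missing child this holds with $S=\{0\}$. Assume it for $v'$ and $v''$.

The set $Y=\Z+S_{v'}+\eta_{v'}S_{v''}$ meets every closed interval of length $\eta_{v'}2^{-\rho_{v''}}$. To see this, list the sets $u+\eta_{v'}S_{v''}$ for $u\in\Z+S_{v'}$ one after another, each in increasing order. Consecutive values of $u$ differ by at most $\eta_{v'}$. Hence the resulting sequence runs from $-\infty$ to $\infty$ and never increases by more than $\eta_{v'}2^{-\rho_{v''}}$.

The prescription at $v$ holds whenever $y=r_v+x_{v'}+\eta_{v'}x_{v''}$ lies in one of a family of intervals that repeats with period $K_v/R_v$. These intervals have length $(1-3\epsilon)2^{-e_vw}K_v/R_v$. By \eqref{eq_slack}, this length is at most $2$ and at least
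\[
\frac{1-3\epsilon}{1+2\epsilon}\cdot2^{1/n^2}\cdot2^{-\rho_{v'}-\rho_{v''}}\ge\eta_{v'}2^{-\rho_{v''}}.
\]
So each interval contains a point of $Y$. Since $0\le y-r_v<2$, the integers $r_v$ that extend to a solution have gaps at most $K_v/R_v+4$. Adding $K_v$ to $r_v$ does not change $o_v$, because $R_v$ is an integer. We may therefore reduce $r_v$ modulo $K_v$. The gaps of $S_v+\Z$ are then at most $1/R_v+4/K_v\le2^{-\rho_v}$, which proves \eqref{eq_gaps}.

\paragraph{Data structure construction and space analysis.}
Feed all emitted words and the last $m'$ coordinates of $z$ into the circuit of Lemma~\ref{lem_mds}, padded with zero inputs. Let $k$ be the number of live words plus the number of full sets $J_v$. Choose these $k$ inputs so that the first $k$ output cells equal $k$ words of the payload not assigned to gates. By \eqref{eq_gaps}, we can realize the chosen live words and also make the first $\lfloor\rho_{\rm root}\rfloor$ binary digits of $x_{\rm root}$ equal further payload bits.

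The memory consists of $z$, the cells and the rest of the payload. We have saved
\[
X=kw+\lfloor\rho_{\rm root}\rfloor\ge\lg|Z|-1-2m/n^2\ge\lg|Z|-2
\]
bits, by \eqref{eq_slack} and \eqref{eq_telescope}. Thus $L=15wm+wm'+|\Pi|-X$ is as claimed. Each level of the tree uses $m\cdot w^{O(1)}$ gates, so the payload is long enough if $c_0$ is large.

\paragraph{Query algorithm.}
The decoder finds $X$ from $L$. Since $w\le\lfloor\rho_{\rm root}\rfloor<2w$, this determines both $k$ and $\lfloor\rho_{\rm root}\rfloor$, and hence the location of every payload bit. We pad with unused gates so that all levels have equally many gates and all nodes of a level have the same layout. Then $O(1)$ divisions turn the index of a gate into its level, node, instruction, layer and wire, and so into its rule.
\end{proof}

\subsection{General Graphs}\label{sec_general}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
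The data structure consists of a preamble with $O(1)$ fields, followed by one instance of Lemma~\ref{lem_box}.

\paragraph{Components.}
Split $x$ into its $O(1)$ maximal \emph{segments} $y_i$ inside strongly connected components, and let $y_i$ have $n_i$ steps. Let $\lambda=\max_C\lambda_C$, and call a component \emph{dominant} if $\lambda_C=\lambda$. Let $r$ be the largest number of dominant components that a single walk can meet. Then
\begin{equation}\label{eq_count}
\bOne^\top A^n\bOne=\Omega(n^{r-1}\lambda^n).
\end{equation}
Indeed, fix a walk that meets $r$ dominant components and ends in the last one. In each of the first $r-1$, insert a closed walk whose length is a multiple of the period between $n/(4r)$ and $n/(2r)$. Then extend the walk to length $n$ inside the last component. There are $\Omega(n^{r-1})$ choices of lengths. They give disjoint sets of walks, each of total weight $\Omega(\lambda^n)$ by \eqref{eq_perron}.

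The preamble lists the first vertex of every segment. It gives $n_i$ in $\lg n+O(1)$ bits for dominant segments, and by an Elias code for the others. The length of the last dominant segment, if there is one, is omitted because the other lengths determine it. In a non-dominant component $C$ with an edge, the Elias code has at most $n_i\lg(\lambda/\lambda_C)+O(1)$ bits. In a component without edges, $n_i=0$. By \eqref{eq_perron} and \eqref{eq_count}, these fields take at most
\[
\lg(1/\mu(x))-\sum_i\lg(1/P(y_i))+O(1)
\]
bits. They already determine the non-branching segments. It remains to store the branching segments in $\sum_i\lg(1/P(y_i))+O(1)$ bits.

\paragraph{Blocks and tails.}
Let $B=\Theta(w^{3c_0+200})$ be a multiple of all periods. Cut each branching segment into \emph{blocks} of $B$ steps and a \emph{tail} of fewer steps. The endpoints of blocks are the \emph{milestones}.

View a walk as a string of edges, and label it by its length, endpoints and edge counts. Strings that are not walks get a dummy label. If $A$ is a $0/1$ matrix, omit the counts. In both cases the label $\varphi$ determines the probability $P(\varphi)$ of the walk. Apply Lemma~\ref{lem_block}, with $T=\poly\lg n$ or $T=O(1)$ respectively.

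Given the first vertex and the length of a tail, the numbers $N(\varphi)P(\varphi)$ sum to $1$. So there is a prefix code with lengths $\lceil\lg(2/(N(\varphi)P(\varphi)+1/T))\rceil$. These are at most $\lg T+2$, and the code is decoded by table lookup. We put the first vertex, the codeword, the spill and the body in the preamble. This takes $\lg(1/P(\varphi))+O(1)$ bits. If there are no blocks, only the padding step below remains.

\paragraph{Milestones.}
Every milestone other than the first of its segment gets a coordinate in $[2^{15w}]$. The vertex $v$ is represented by an interval of length $\lfloor2^{15w}\pi(v)\rfloor$, with $\pi$ from Lemma~\ref{lem_markov}(b).

We count the \emph{cost} of an item as its contribution to $|\Pi|+\lg(1/\delta)$ and to the preamble. A milestone $v$ that follows $u$ costs $\lg(1/P^B(u,v))+O(n^{-6})$. A block from $u$ to $v$ has label $\varphi$ with conditional probability
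\[
q(\varphi)=N(\varphi)P(\varphi)/P^B(u,v).
\]
It thus suffices to store each block at cost $\lg(N(\varphi)/q(\varphi))+O(n^{-6})$.

Call a block and its label \emph{common} if $q(\varphi)\ge2^{-8w}$, and \emph{rare} otherwise. Every block gets a \emph{header} coordinate in $[2^{15w}]$. This range starts with $n^2$ \emph{escape} intervals of length $2^{14w}$. After them, each common label with the given endpoints gets one interval for each value of its spill, of length
\[
\bigl\lfloor(1-n^{-8})\,2^{15w}q(\varphi)/K(\varphi)\bigr\rfloor\ge2^{4w}.
\]
We order the labels by the total length of their intervals. A header is then decoded in constant time from itself and the two milestones. We tabulate the logarithms of all interval lengths, as Lemma~\ref{lem_box} requires.

\paragraph{Common blocks.}
For a common label, $N(\varphi)P(\varphi)\ge2^{-O(w)}$. Apply Lemma~\ref{lem_markov}(c) to $f=\lg(1/P)$. It gives $\lg(1/P(\varphi))=\theta B\pm B^{2/3}$, where $\theta>0$ depends only on the component. Hence $M(\varphi)=\theta B\pm2B^{2/3}$.

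The body is written in a \emph{slot}. Its \emph{fixed part} consists of $\lfloor(\theta B-2B^{2/3})/w\rfloor$ words of the payload. Its remaining part consists of $\lceil B^{2/3}\rceil$ coordinates in $[2^w]$, and those that the body does not reach are left free. The cost is
\[
M(\varphi)+\lg(K(\varphi)/q(\varphi))+O(n^{-6})\le\lg(N(\varphi)/q(\varphi))+O(n^{-6}).
\]
A segment with $k$ blocks, $k'$ of them common, has $k'$ slots. A common block with index $j\le k'$ uses slot $j$. The later common blocks use the remaining slots, which are listed in a directory of $k-k'$ words in the payload.

\paragraph{Rare blocks.}
For a rare block, we write its label, spill and body as a \emph{record} in the payload. This takes at most $\lg N(\varphi)+4w$ bits. Since $q(\varphi)<2^{-8w}$, we can pad the record to exactly $\lfloor\lg(N(\varphi)/q(\varphi))\rfloor-3w$ bits. The header lies in the escape interval whose index is the address of the record.

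The header costs $w$ bits, and the block's share of the directory costs another $w$. For each segment, the preamble gives the number of rare blocks and the total length of their records by Elias codes. This costs $O(1)$ bits if there are none, and at most $w$ bits otherwise. So rare blocks also stay within their budget.

\paragraph{Putting the parts together.}
Every block contributes $\Theta(B)$ bits to the payload. For rare blocks this follows from Lemma~\ref{lem_markov}(a). Every block contributes $O(B^{2/3})$ coordinates, so Lemma~\ref{lem_box} applies by the choice of $B$. Including the preamble, we use $L'\le\lg(1/\mu(x))+O(1)$ bits.

Choose $C_A$ so that $s-L'\ge5$. Then the Elias code of $s-L'$ has at most $s-L'$ bits. Write this code, then the $L'$ bits, then zeros up to length $s$.

A query parses the preamble, which together with $s$ gives all the parameters of Lemma~\ref{lem_box}. It finds the label, spill and body of the relevant block or tail in constant time. It then descends $O(\log_bB)$ levels by Lemma~\ref{lem_block}. All the tables together have $T^b\poly\lg n$ bits.
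\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_dict}]
Take $A(a,a')=f_{a'}/n$ and prepend an arbitrary symbol. Then $\lg(1/\mu(x))=H_0+O(1)$. The steps of this chain are independent and all weights are at least $\gamma$, so the constants above depend only on $\gamma$. The bound for membership follows from Stirling's formula.
\end{proof}

\section{Prefix-Free Codes}

From now on we work in the cell-probe model.

\subsection{Sampling a Slice with Constantly Many Probes}

Let $p$ be bounded away from $0$ and $1$, and let $P_p$ be the law of independent bits with mean $p$. Let $\lg^{100}n\le k\le\poly\lg n$ and $\Delta=k^{0.51}$. Let $m\ge2$ be a power of two with $mk\le n$.

\begin{lemma}\label{lem_sampler}
There is a sampler with a seed of $O(mk/w)$ random words and oracle access to integers $c_v\in[pk-\Delta,pk+\Delta]$, $v\in[m]$, that computes each of its $mk$ output bits with $O(1)$ probes to the seed and the oracle. For every oracle $c$ there is an exceptional set of $P_p$-measure $O(n^{-2})$, outside which every string $y$ of weight $\sum_vc_v$ is output with probability at least
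\[
(1-o(1))\sqrt{2\pi p(1-p)mk}\cdot P_p(y).
\]
\end{lemma}

Put $l=\lceil k^{0.02}\rceil$, $\sigma=k^{0.35}$ and $\varsigma=\sigma\sqrt{2\lg m}$. Note that $\lg m\le k^{0.01}$. A quantity is \emph{negligible} if it is $2^{-\Omega(k^{0.02})}$, which is $n^{-\omega(1)}$. We write $\phi_\sigma$ for the density of $N(0,\sigma^2)$, and $G,G'$ for independent standard Gaussians. We extend the binomial distribution to an entire function,
\[
\beta(z)=\frac{k!\,p^z(1-p)^{k-z}}{\Gamma(z+1)\Gamma(k-z+1)}.
\]
By Stirling's formula, in the complex disc $|z-pk|\le4\Delta$ we have
\begin{equation}\label{eq_stirling}
(\ln\beta)'=O(\Delta/k),\qquad(\ln\beta)''=-\frac{1+o(1)}{p(1-p)k}.
\end{equation}

We need two auxiliary lemmas. The first removes Gaussian noise from a binomial variable.

\begin{lemma}\label{lem_deconv}
There is a probability density $g$ on $[pk-3\Delta,pk+3\Delta]$ such that $g*\phi_\varsigma$ equals $\beta$ on $[pk-2\Delta,pk+2\Delta]$ up to negligible relative error.
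\end{lemma}
\begin{proof}
For $|y-pk|\le3\Delta$, put $g(y)=\E[\beta(y+\ii\varsigma G)\,;\,|G|\le l]$. This is real by symmetry. Since $\varsigma l\Delta/k=o(1)$, \eqref{eq_stirling} gives $g(y)=(1+o(1))\beta(y)>0$.

For $|y-pk|\le2\Delta$, the value $(g*\phi_\varsigma)(y)$ is the integral of $\beta(y+\varsigma(G'+\ii G))$ over an event that contains the disc $G^2+G'^2\le l^2$. By the mean value property, the disc contributes $(1-e^{-l^2/2})\beta(y)$. The rest contributes $O(e^{-l^2/2})$. This is negligible relative to $\beta(y)\ge e^{-O(k^{0.02})}$.

Now sum $g*\phi_\varsigma$ over the integers. By Poisson summation, the result is $\int g$ up to negligible error. The integers within $2\Delta$ of $pk$ contribute $1$ up to negligible error. The others contribute a negligible amount, since $g$ is negligible at distance more than $\Delta$ from $pk$. So normalizing $g$ changes it negligibly.
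\end{proof}

The second lemma builds a discrete Gaussian from terms that each see just one noisy estimate of its center.

\begin{lemma}\label{lem_flow}
Suppose we can draw independent samples of a variable $Y\in[-5\Delta,5\Delta]$ with unknown mean $F$. We can generate an integer $\xi+\zeta_1+\cdots+\zeta_J$ whose law is within negligible $\ell_1$ distance of $\phi_\sigma(\,\cdot-F)$. Here $\xi$ and $J$ are independent integers with fixed laws, $|\xi|\le\sigma l$, and $J\le20l\Delta$. Each integer $\zeta_j\in[-l,l]$ depends on one sample of $Y$ and on private randomness.
\end{lemma}
\begin{proof}
Let $d$ range over $\pm1,\ldots,\pm l$, and consider the central difference coefficients
\[
\chi_d=\frac{(-1)^{d+1}(l!)^2}{d\,(l-d)!\,(l+d)!}.
\]
They satisfy $|\chi_d|\le1$ and $\chi_{-d}=-\chi_d$. By Lagrange interpolation, $\sum_d\chi_dQ(d)=Q'(0)$ for all polynomials $Q$ of degree at most $2l$. So $S(\theta)=\sum_d\chi_d\sin d\theta$ satisfies $|S(\theta)-\theta|\le2l(l|\theta|)^{2l+1}$ for real $\theta$.

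Let $J$ be Poisson with mean $10l\Delta$. Given its sample $Y$, let $\zeta_j=d$ with probability $(5\Delta+\chi_dY)/(10l\Delta)$. The numbers of terms equal to each $d$ are then independent Poisson variables with means $5\Delta+\chi_dF$. Thus $\sum_j\zeta_j$ has characteristic function
\[
\exp\bigl(-\Psi(\theta)+\ii FS(\theta)\bigr),\qquad\text{where }\Psi(\theta)=5\Delta\sum_d(1-\cos d\theta).
\]
Define a real signed measure on $\Z$ by
\[
\nu(t)=\frac1{2\pi}\int_{\mathbb R}\exp\bigl(-\sigma^2\theta^2/2+\Psi(\theta)-\ii\theta t\bigr)\,d\theta.
\]
Its convolution with the law of $\sum_j\zeta_j$ is $\frac1{2\pi}\int\exp(-\sigma^2\theta^2/2+\ii FS(\theta)-\ii\theta t)\,d\theta$. Splitting this integral at $|\theta|=l/\sigma$ shows that it differs negligibly from $\phi_\sigma(t-F)$.

It remains to show that $\nu$ is close to a probability distribution. Shift the contour to $\theta=(u-\ii a)/\sigma$ with $u$ real, where $a$ is $t/\sigma$ clipped to $[-l,l]$. On this line,
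\[
|\Psi(\theta)|\le10\Delta l^3|\theta|^2=o(1)\cdot(1+u^2),
\]
because $\Delta l^5/\sigma^2=o(1)$. For $|t|\le\sigma l$ we get $\nu(t)=\phi_\sigma(t)\E[e^{\Psi((G-\ii a)/\sigma)}]=(1+o(1))\phi_\sigma(t)>0$. For $|t|>\sigma l$ we get $|\nu(t)|=O(e^{l^2/2-l|t|/\sigma})$, and the sum of these terms is negligible. By Poisson summation, $\sum_t\nu(t)=\sum_{j\in\Z}e^{-2\pi^2\sigma^2j^2}$, which is negligibly close to $1$.

Draw $\xi$ from $\nu$ restricted to $[-\sigma l,\sigma l]$ and normalized, and truncate $J$ at $20l\Delta$. Both changes are negligible. Up to negligible mass, the two laws being compared are supported on $\poly(k)$ integers, so the point-wise bound gives the $\ell_1$ bound.
\end{proof}

We also use the smoothing lemma for lattices, from \cite[Lemma 3.3]{MR07} and \cite[Claim 3.8]{Reg09}. Let a lattice $\mathcal L$ of rank $r$ contain $r$ linearly independent vectors of length at most $2$, and let $\sigma^2\ge\ln(2r(1+1/\epsilon))$. Then every spherical Gaussian density of standard deviation $\sigma$ on the span of $\mathcal L$, with any center, sums over $\mathcal L$ to $(1\pm\epsilon)/\det\mathcal L$.

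\begin{proof}[Proof of Lemma~\ref{lem_sampler}]
The output consists of $m$ strings of length $k$, indexed by the vertices of the hypercube $\{0,1\}^{\lg m}$. We first sample their weights $s_v$, and then uniform strings with these weights.

\paragraph{The weights.}
Orient each edge from its endpoint with a $0$ to its endpoint with a $1$. For a function $f$ on the edges, let $\partial f(v)$ be the outflow at $v$ minus the inflow. Draw independent variables $g_v$ with the density of Lemma~\ref{lem_deconv}, and $h_e\sim N(0,\sigma^2)$. Put
\[
u_v=g_v+\sum_{e\ni v}h_e-c_v.
\]
For an edge $e$ in direction $j$, let $Q_e$ be the set of vertices that agree with its endpoints in all coordinates after $j$. Let $F_e$ be the average of $(-1)^{a_j}u_a$ over $a\in Q_e$.

Let $U_j(v)$ be the average of $u$ over the vertices that agree with $v$ after coordinate $j$. The edge at $v$ in direction $j$ contributes $U_{j-1}(v)-U_j(v)$ to $\partial F(v)$. Hence $\partial F=u-\bar u$, where a bar denotes the average over all vertices.

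To estimate $F_e$, pick $a\in Q_e$ and an edge $e'\ni a$ uniformly, and take
\[
Y=(-1)^{a_j}(g_a-c_a+h_{e'}\lg m).
\]
This takes $O(1)$ probes and has mean $F_e$. Truncating each $h_e$ at $\pm\sigma l$ has a negligible effect and ensures $|Y|\le5\Delta$. Use Lemma~\ref{lem_flow} to generate an integer $f_e$ for every edge, independently given $g$ and $h$. Set $s=c+\partial f$.

\paragraph{Their distribution.}
Up to negligible $\ell_1$ error, $h$ is untruncated and, given $g$ and $h$, the flow $f$ has mass function $\prod_e\phi_\sigma(f_e-F_e)$. Let $Q^*$ be the resulting measure on vectors $s$.

The map $\partial$ sends integer flows onto the integer vectors with sum zero. Its kernel is spanned by the $4$-cycles of the hypercube, which have Euclidean length $2$. By the smoothing lemma, we may replace the sum over a fiber of $\partial$ by an integral. So, up to negligible relative error, $Q^*(s)$ is the density at $s$ of $c+\partial(F+\mathcal N)$, where the $\mathcal N_e\sim N(0,\sigma^2)$ are independent. This density is taken in the first $m-1$ coordinates. There is no extra factor, because these coordinates of $\partial f$ and the values of $f$ outside a spanning tree form a unimodular coordinate system.

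Now
\[
c+\partial(F+\mathcal N)=X-\bar X+\bar c,\qquad\text{where }X_v=g_v+\sum_{e\ni v}(h_e\pm\mathcal N_e),
\]
and the two endpoints of an edge get opposite signs. The variables $h_e+\mathcal N_e$ and $h_e-\mathcal N_e$ are independent. Hence the $X_v$ are \emph{independent}, with density $g*\phi_\varsigma$. The substitution $X=s+\tau\bOne$ has Jacobian $m$, so the density in question is
\[
m\int_{\mathbb R}\prod_v(g*\phi_\varsigma)(s_v+\tau)\,d\tau.
\]
Suppose that $\sum_vs_v=\sum_vc_v$ and that $|s_v-pk|\le\Delta$ for all $v$. Put $a=\sum_v(\ln\beta)'(s_v)$. By Lemma~\ref{lem_deconv} and \eqref{eq_stirling},
\begin{equation}\label{eq_gain}
\frac{Q^*(s)}{\prod_v\beta(s_v)}\ge(1-o(1))\,m\int_{-\Delta}^{\Delta}\exp\Bigl(a\tau-\frac{(1+o(1))m\tau^2}{2p(1-p)k}\Bigr)d\tau\ge(1-o(1))\sqrt{2\pi p(1-p)mk}.
\end{equation}
The last step uses $e^{a\tau}+e^{-a\tau}\ge2$.

\paragraph{The bits.}
The number $s_v-\lfloor pk\rfloor$ is a sum of the terms $c_v-\lfloor pk\rfloor$, $\pm\xi_e$ and $\pm\zeta_{e,j}$ for $e\ni v$ and $j\le20l\Delta$, where $\zeta_{e,j}=0$ for $j>J_e$. Each term is computed with $O(1)$ probes. Represent a term $t$, which has a known integer bound $|t|\le D$, by $2D$ bits of which the first $D+t$ are ones.

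Let $b=\lfloor\lg^{1/3}n\rfloor$. After adding a term that is always zero, the total number $V$ of these \emph{variable} bits is twice a power of $b$, and $V\le k^{0.6}$. Add $k-V$ constant bits, of which $\lfloor pk\rfloor-V/2$ are ones. These $k$ bits have weight $s_v$, and we output them in uniformly random order.

To sample this order, apply Lemma~\ref{lem_block} with letter counts as labels. It applies to strings of length at most $k$ over at most $b$ letters, since $(k+1)^{b^2}\le n$. A random spill and body give a string with prescribed counts that is within $O(n^{-6})$ of uniform. One descent takes $O(1)$ probes and finds a letter together with its rank among equal letters.

First sample a string of length $k$ over $\{0,1,*\}$, in which $*$ marks the positions of the variable bits. Then sample a permutation of the $V$ variable bits. For this, split them at random into two equal classes, and recursively split each class into $b$ equal classes. The recursion has constant depth. An output bit thus finds, with $O(1)$ probes, the single term that it needs.

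\paragraph{Precision and seed length.}
Round all real variables and probabilities to $O(w)$ bits, so that each variable and each $\zeta_{e,j}$ uses $O(1)$ random words. A vertex then uses $O(k+Vw)=O(k)$ random bits. The output is within $\ell_1$ distance $n^{-3}$ of the ideal measure, which draws weights from $Q^*$ and then uniform strings.

The strings whose probability is below $1-1/n$ times their ideal mass have total ideal mass at most $n^{-2}$. Where \eqref{eq_gain} applies, the ideal mass is at least $P_p$. The strings with $|s_v-pk|>\Delta$ for some $v$ have negligible $P_p$-measure. This proves the lemma.
\end{proof}

\subsection{From Samplers to Data Structures}

The next lemma stores some seed of an output in about as many bits as the probability of that output warrants. It requires that a constant fraction of the seed be determined by the output.

\begin{lemma}\label{lem_cover}
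Fix $\gamma>0$. Let $N\le n$ be large, and let $F\subseteq[N]$ have size at least $\gamma N$. For every $s$ there is a random map $\Phi:\{0,1\}^s\to[2^w]^N$, in which each output word depends on $O_\gamma(1)$ input words, with the following property. Let $Z\subseteq[2^w]^N$ have density $\delta\ge2^{r-s}$, where $r\ge0$, and let all points of $Z$ agree on $F$. Then the image of $\Phi$ misses $Z$ with probability at most $2^{1-r}+n^{-3}$.
\end{lemma}
\begin{proof}
If $s\ge Nw$, use a projection. Otherwise split the input into $M=\lfloor s/w\rfloor$ cells of between $w$ and $2w$ bits. Since $\delta\le2^{-w|F|}$, we may assume $\gamma N\le M\le N$. We choose a set $\Gamma(j)$ of $O_\gamma(1)$ cells for each output $j$, such that for some constant $\alpha>0$:
\begin{enumerate}
\item[(i)] every set of $k\le\alpha M$ cells meets $\Gamma(j)$ for at least $3k$ indices $j\in F$;
\item[(ii)] every set of $k\le(1-\alpha)M$ cells contains $\Gamma(j)$ for at most $k/2$ indices $j$.
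\end{enumerate}
For (i), take a bounded-degree expander on the cells in which sets of size at most $\alpha M$ expand by a factor of $3\lceil1/\gamma\rceil$. Distribute its vertices among the $j\in F$, at most $\lceil1/\gamma\rceil$ to each, and put their neighbors in $\Gamma(j)$. For (ii), add $t$ random cells to every $\Gamma(j)$. By a union bound, (ii) fails with probability at most
\[
\sum_{1\le k\le(1-\alpha)M}\Bigl(\frac{eM}k\cdot\frac{2eN}k\cdot\Bigl(\frac kM\Bigr)^{t/2}\Bigr)^k,
\]
which is less than $1$ for a large constant $t$.

Let output $j$ be an independent, uniformly random function of the cells in $\Gamma(j)$. Let $X$ count the inputs mapped into $Z$, so that $\E X=2^s\delta$. Fix an input $y$, condition on a value $\Phi(y)\in Z$, and consider any input $y'$. The outputs for which $\Gamma(j)$ contains a cell where $y'$ differs from $y$ are uniform and independent.

If $y'$ agrees with $y$ on $k\le(1-\alpha)M$ cells, then $\Phi(y')\in Z$ with probability at most $\delta2^{wk/2}$, by (ii). If they differ on $k\le\alpha M$ cells, this probability is at most $2^{-3wk}$, by (i). Therefore
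\[
\frac{\E X^2}{\E X}\le\sum_{k\ge0}M^k2^{s-wk}\delta2^{wk/2}+\sum_{k\ge0}M^k2^{2wk}2^{-3wk}\le(1+n^{-3})\E X+2.
\]
Chebyshev's inequality completes the proof.
\end{proof}

\subsection{Recovering the Cost of the Header}

\begin{proof}[Proof of Theorem~\ref{thm_prefix}]
Let $P$ be the transition matrix. We may assume there are at least two states. It suffices to achieve expected length $\E\lg(1/P(x))+O(1)$, where $P(x)$ is the probability of $x$ given $v_0$.

\paragraph{Counts.}
Let $\cnt(y)$ be the vector of edge counts of a walk $y$. Fix a vertex, and consider the differences $\cnt(y)-\cnt(y')$ of closed walks of equal length at this vertex. They form a lattice. It contains the difference of any two walks with the same length and endpoints, since we can close both in the same way.

Let $d$ be its rank, and choose a basis $\cnt(\beta_i)-\cnt(\alpha_i)$, $i=1,\ldots,d$. To each pair, prepend its own closed walk, taking these to be distinct and of equal length. Then append closed walks, using aperiodicity, so that the $2d$ walks are distinct and have a common length $l_0$.

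Let $\psi_1,\ldots,\psi_d$ be linear functionals dual to this basis, and put
\[
t_i(j)=\lfloor\psi_i(\cnt(v_0,\ldots,v_j))\rfloor.
\]
The fractional part that is dropped depends only on $v_0$, $v_j$ and $j$. It follows that the \emph{type} $(v_0,v_n,t_1(n),\ldots,t_d(n))$ determines $\cnt(x)$, and hence $P(x)$.

\paragraph{Switches.}
Use the blocks of Section~\ref{sec_general}, with $B$ a multiple of $l_0$ and $b=\lfloor\sqrt{\lg n}\rfloor$. The tail is stored by the prefix code given there, so assume that $B$ divides $n$. As letters we now use the consecutive \emph{pieces} of $l_0$ steps. A label records the length, the endpoints and the number of occurrences of each piece.

Let $m$ be the largest power of two not exceeding $n/(2B)$. Divide the blocks into $m$ \emph{groups} of two to four consecutive blocks, and call the first block of each group \emph{active}. Let $k=\lfloor c'B\rfloor$ for a small constant $c'>0$. In an active block, the first $k$ pieces that belong to $\{\alpha_i,\beta_i\}$ are the \emph{switches of kind $i$}.

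The \emph{skeleton} of $x$ is what remains when we forget which of its two values each switch takes. Given the skeleton, the switches are independent. One of kind $i$ equals $\beta_i$ with probability $p_i=P(\beta_i)/(P(\alpha_i)+P(\beta_i))$. Let $s_{i,v}$ be the number of switches in group $v$ that equal $\beta_i$.

Let $\theta_i$ be the stationary mean of $\psi_i$ per step. Call $x$ \emph{typical} if:
\begin{itemize}
\item all blocks are common, and every active block has $k$ switches of each kind;
\item $|s_{i,v}-p_ik|\le\Delta/2$ for all $i$ and $v$;
\item each $t_i$ increases by $\theta_iB\pm\Delta/20$ across every block.
\end{itemize}
A block is rare with probability at most $T2^{-8w}$. By Lemma~\ref{lem_markov}(c), applied to $P$ and to the chain of pieces, and by Hoeffding's inequality, $x$ is typical with probability at least $1-n^{-10}$.

For a group $v$ that runs from step $j$ to step $j'$, define
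\[
c_{i,v}=\lfloor t_i(n)j'/n\rfloor-\lfloor t_i(n)j/n\rfloor-\bigl(t_i(j')-t_i(j)-s_{i,v}\bigr).
\]
Then $\sum_vc_{i,v}=\sum_vs_{i,v}$, and $|c_{i,v}-p_ik|\le\Delta$ for typical $x$. The term in parentheses is unchanged when a switch is flipped. So $c_{i,v}$ depends only on $t_i(n)$ and the skeleton.

\paragraph{A sampler for each type.}
The seed has a base part and $d$ seeds for Lemma~\ref{lem_sampler}. The base part consists of the milestone coordinates, the block headers and one complete slot for each block. By the cost calculation in Section~\ref{sec_general}, each typical walk $x'$ from $v_0$ is represented by a box of base parts of density at least $(1-o(1))P(x')$. These boxes are disjoint.

To output a piece, read it from $x'$ and check its rank to see whether it is a switch. If it is a switch of kind $i$, replace it according to the corresponding bit of the $i$th sampler. The oracle of that sampler is $c_{i,\cdot}$, computed from the given type and the skeleton of $x'$. An oracle call takes $O(1)$ probes: the block labels give the increase of $t_i$, and one descent to the last switch of kind $i$ gives $s_{i,v}$.

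Call a typical $x$ \emph{good} if typical walks carry at least half the probability of its skeleton, and, for each $i$, its switches of kind $i$ avoid the exceptional set of $c_{i,\cdot}$. For a fixed skeleton, $t_i(n)$ takes $O(n)$ values. So $x$ is good with probability $1-O(1/n)$.

For good $x$, let $Z_x$ be the set of seeds whose base part represents a typical $x'$ with the skeleton of $x$, and whose other parts produce the switches of $x$. All these seeds output $x$. Since $mk=\Theta(n)$, Lemma~\ref{lem_sampler} shows that $Z_x$ has density
\[
\Omega\bigl(n^{d/2}P(x)\bigr).
\]
The seed has $O(n/w)$ words. All points of $Z_x$ agree on the fixed parts of the slots of inactive blocks, which occupy $\Omega(n/w)$ words. Thus Lemma~\ref{lem_cover} applies.

\paragraph{The code.}
For every type and every $r=1,\ldots,\lceil\lg n\rceil$, draw a map $\Phi$ with input length
\[
s=\bigl\lceil\lg(1/P(x))-\tfrac d2\lg n\bigr\rceil+C+r,
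\]
where $C$ is a large constant. For good $x$, take the least $r$ whose map hits $Z_x$. Write a flag bit, the type, $r$ in unary, and a preimage of a point of $Z_x$. The expected contribution of $r$ is $O(1)$.

To write $t_i(n)$, divide $t_i(n)-\lfloor\theta_in\rfloor$ by $\lceil\sqrt n\rceil$. Write the remainder in binary, and the quotient by a sign and an Elias code. By Lemma~\ref{lem_markov}(c), the type takes $\frac d2\lg n+O(1)$ bits in expectation, which is exactly what $s$ saves.

With probability $O(1/n)$, either $x$ is not good or no $r$ works. We then set the flag and use Theorem~\ref{thm_main} with $A=P$, preceded by the size of that data structure. This costs $O(\lg n)$ extra bits, and so $o(1)$ in expectation.

Finally, fix maps for which the expected length is at most its average. The first $O(1)$ fields of a codeword are self-delimiting and determine its length, so the code is prefix-free. The decoder parses these fields and runs the sampler, computing each seed word with $O(1)$ probes.
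\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_slice}]
Let $p=K/n$. By Stirling's formula, every string $x$ of weight $K$ satisfies
\begin{equation}\label{eq_slice}
\sqrt{2\pi p(1-p)n}\cdot P_p(x)=(1+o(1))\Big/\binom nK.
\end{equation}

For the first item, let $m$ be the largest power of two with $k=\lfloor n/m\rfloor\ge\lg^{100}n$. Fewer than $m$ positions lie outside the $m$ strings of Lemma~\ref{lem_sampler}. Sample each of them from its own word, with mean $p\pm2^{-w}$, and assign them to distinct indices $v$. Split $K$ into $m$ nearly equal integers, and let $c_v$ be the $v$th of these minus the bit assigned to $v$, if any. Since $mk=(1-o(1))n$, the lemma and \eqref{eq_slice} show that all but an $O(n^{-3/2})$ fraction of the strings of weight $K$ are output with probability at least $(1-o(1))/\binom nK$.

For the second item, repeat the proof of Theorem~\ref{thm_prefix} for independent bits of mean $p$. Take $d=1$, let the pieces be single bits with $\alpha_1=0$ and $\beta_1=1$, and let $t_1(j)$ count the ones among the first $j$ bits. The type now follows from $K$ and the tail, so it is not stored. With a single value of $r$, the space is
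\[
\lg(1/P_p(x))-\tfrac12\lg n+r+O(1)=\lg\binom nK+r+O(1).
\]
By \eqref{eq_slice}, all but an $O(n^{-1/2})$ fraction of the strings of weight $K$ are good. A shared random permutation of the positions makes the input uniform among strings of weight $K$, and Lemma~\ref{lem_cover} gives the stated failure probability.
\end{proof}

\end{document}
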